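\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\bt}{{\bf t}}
\newcommand{\bn}{{\bf n}}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On stationary Prandtl--Batchelor flows in multiply connected domains and in solid tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}
We consider the stationary Navier--Stokes equations in a bounded container whose walls slide along themselves. The container is a smooth plane domain of any shape and connectivity, or a three-dimensional domain of revolution which does not meet its axis. Swirl is allowed in a solid torus. For all small viscosities we construct solutions which consist of a Batchelor flow and of a closed Prandtl layer on each wall. The wall speed is subject to an explicit finite-dimensional condition, and nothing is assumed about the streamlines away from the walls. The result covers Wood's problem of two slightly eccentric rotating cylinders, and any number of thin spinning rods in a rotating drum.

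\medskip
\noindent{\bf Keywords}\, Navier--Stokes equations $\cdot$ inviscid limit $\cdot$ Prandtl--Batchelor theory $\cdot$ boundary layer $\cdot$ axisymmetric flows

\medskip
\noindent{\bf Mathematics Subject Classification}\, 35B25 $\cdot$ 35Q30 $\cdot$ 76D05 $\cdot$ 76D10

\section{Introduction}

A viscous fluid in a closed container can be kept in steady motion by walls that slide along themselves. At small viscosity the flow should solve the Euler equations outside thin boundary layers, but there is no inflow condition to single out one Euler solution. Prandtl \cite{Pr} and Batchelor \cite{Ba} argued that viscosity makes the choice. The vorticity should become constant in a plane flow, and proportional to the distance from the axis in an axisymmetric flow. According to Batchelor, Feynman and Lagerstrom \cite{FL}, and Wood \cite{W1}, the remaining constants are fixed by the requirement that the boundary layers close up on themselves. Leray's method gives a stationary solution for every viscosity, but its bounds degenerate in the limit. The problem is therefore to prove that Navier--Stokes flows of the predicted form exist.

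We treat this problem for containers with any number of walls, and for three-dimensional containers of revolution. Several walls are needed if the walls are to be rigid, since a single rotating circle produces only a rigid rotation of the fluid. The simplest nontrivial rigid configuration is a pair of eccentric rotating cylinders, for which Wood \cite{W2} gave a formal expansion in 1957.

The plane and axisymmetric problems can be written together. Let $D\subset\R^2$ be a bounded connected open set with smooth boundary. We call the components $\Sigma_0,\dots,\Sigma_N$ of $\partial D$ the walls. In the \emph{plane case} we put $\rho=1$. In the \emph{axisymmetric case} we assume $\overline D\subset\{x_1>0\}$ and put $\rho=x_1$; the container is then obtained by rotating $D$ about the $x_2$-axis. We write $v^\perp=(-v_2,v_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, $\rot v=\partial_1v_2-\partial_2v_1$, and $Lv=\rho^{-1}\nabla^\perp(\rho\rot v)$. The equations are
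\begin{equation}\tag{NS$_\nu$}\label{NS}
\left\{\begin{aligned}
u\cdot\nabla u+\nabla p-\nu Lu&=\Gamma^2\rho^{-3}\nabla\rho\,,\qquad \dv(\rho u)=0 &&\text{in }D,\\
(\rho u+2\nu\nabla\rho)\cdot\nabla\Gamma&=\nu\dv(\rho\nabla\Gamma)&&\text{in }D,\\
u=g\,\bt\,,\qquad\Gamma&=h&&\text{on }\partial D.
\end{aligned}\right.
\end{equation}
In the axisymmetric case $u$ is the meridional velocity and $\Gamma/\rho$ is the swirl velocity. In the plane case the first line is the usual Navier--Stokes system, and $\Gamma$ may be ignored. The function $g>0$ is the wall speed. The unit tangent $\bt$ gives the direction of motion, which may be chosen separately on each wall.

The expected limits are the \emph{Batchelor flows}, that is, the elements of
\[
\E:=\{P\in C^\infty(\overline D)^2 \mid \dv(\rho P)=0,\ \ P\text{ is tangent to }\partial D,\ \ \rho^{-1}\rot P\text{ is constant}\},
\]
together with a constant $\Gamma$. The space $\E$ has dimension $N+1$. We write $U_P=P\cdot\bt|_{\partial D}$.

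We briefly review what is known. Kim \cite{Kim} constructed the closed boundary layer in a disk. Fei, Gao, Lin, and Tao constructed the Navier--Stokes flows in a disk \cite{F1} and in a concentric annulus \cite{F2}, for wall speeds close to constants. Later works treat a disk with a point vortex \cite{CFLZ}, the exterior of a disk \cite{PZ}, large annuli \cite{PZZ}, and flat periodic channels \cite{JT,CWW}. In all of these the walls are concentric circles or parallel lines. For a simply connected plane domain of general shape, Drivas, Iyer, and Nguyen \cite{DIN} constructed the boundary layer when $g$ is a small smooth perturbation of some $U_P$. They conjectured that it is realized by Navier--Stokes flows if $P$ has a single eddy. In the converse direction, Gui, Xie, and Xu \cite{GXX} identified the possible inviscid limits without assuming closed streamlines; there a convergent family of solutions is part of the hypothesis. Layers of finite length along moving walls were justified by Guo and Nguyen \cite{GN} and Iyer \cite{Iy}.

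\medskip
\noindent The present paper goes beyond these works in three respects.

\smallskip
\noindent(1) The domain has arbitrary shape and connectivity, and the limit flow may have any pattern of eddies and separatrices.

\noindent(2) Three-dimensional flows are included, with swirl.

\noindent(3) The boundary layers need not be small.

\medskip
\noindent Separatrices cannot be avoided in (1). By the Poincar\'e--Hopf theorem, a flow which does not vanish on the walls and has only nondegenerate stagnation points has at least $N-1$ saddles.

We now describe the wall speeds that we allow. We say that $P\in\E$ \emph{matches} $g$ if $U_P-g$ has a zero on every wall. Consider the following condition on $g$: every $P$ that matches $g$ satisfies
\begin{equation}\label{C}
\min_{\Sigma_k}U_P>0\,,\qquad \min_{\Sigma_k}U_P^2+\min_{\Sigma_k}\,(g^2-U_P^2)>0\,,\qquad k=0,\dots,N.
\end{equation}
A positive $g\in C^\infty(\partial D)$ is called \emph{admissible} if there is $P_*\in\E$, with $U_*:=U_{P_*}>0$, such that this condition holds for each of the functions
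\[
g_\tau:=(1-\tau)U_*+\tau g\,,\qquad 0\le\tau\le1 .
\]
Admissibility involves neither the viscosity nor the derivatives of $g$. Our main result is the following, where $r={\rm dist}(x,\partial D)$.

\begin{theorem}\label{thm1}
Let $g$ be admissible and let $\kappa\in\R$. There are positive constants $\nu_0,\beta_0,c,C$ with the following property. Let $0<\nu\le\nu_0$. If $N=0$, let $h$ be smooth with $\|h-\kappa\|_{C^1(\partial D)}\le\beta_0$; if $N\ge1$, let $h=\kappa$. Then there are a smooth solution $(u^\nu,\Gamma^\nu)$ of \eqref{NS}, a flow $P^\nu\in\E$, and a constant $\kappa^\nu$, such that
\begin{align}
\|u^\nu\|_{L^\infty(D)}\le C\,,\qquad \|u^\nu-P^\nu\|_{L^2(D)}&\le C\nu^{\frac14}\,,\label{t1}\\
\|e^{cr/\sqrt\nu}\rot(u^\nu-P^\nu)\|_{L^2(D)}&\le C\nu^{-\frac14}\,,\label{t2}\\
\|e^{cr/\sqrt\nu}(\Gamma^\nu-\kappa^\nu)\|_{L^2(D)}&\le C\nu^{\frac14}\,.\label{t3}
\end{align}
Moreover $u^\nu-P^\nu=O(\sqrt\nu)$ uniformly on each compact subset of $D$.
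\end{theorem}

Thus $\rho^{-1}\rot u^\nu$ approaches the same constant in all the eddies. The theorem applies in particular to the following data.

\begin{proposition}\label{examples}
The wall speed $g$ is admissible in each of the following situations.

\noindent{\rm(i)} $D$ and $\rho$ are as above, $P_*\in\E$ satisfies $U_*>0$, and $\|g-U_*\|_{L^\infty}$ is small enough, in terms of $D$ and $P_*$ only.

\noindent{\rm(ii)} $\rho=1$, and $D$ lies between two circles of given radii which rotate rigidly with given nonzero speeds, in equal or opposite directions. The distance between the centers is small enough.

\noindent{\rm(iii)} $\rho=1$, and $D$ is the unit disk with $N$ disks of radius $R$ removed, centered at given distinct interior points $X_1,\dots,X_N$. The outer circle rotates with speed $g_0>0$. The $k$-th small circle rotates in either direction, with a given surface speed $g_k>0$ such that $g_k\ge10\,|X_k|\,g_0$. The radius $R$ is small enough.
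\end{proposition}

Case (i) occurs in every domain for a suitable choice of $\bt$. Indeed, by Hopf's lemma, a nonzero Batchelor flow whose stream function vanishes on $\partial D$ has no zero on $\partial D$.

The starting point of the proof is an idea of Gallagher, Higaki, and Maekawa \cite{GHM}. They linearize around the flow $\alpha x^\perp/|x|^2$ outside a rotating disk, and take the imaginary part of the energy identity for each angular mode. This amounts to testing the equation for the perturbation $v$ with $x^\perp\cdot\nabla v-v^\perp$. The viscous term and the pressure disappear, and the transport terms leave a nonnegative form. Interpolation with a viscous estimate then closes the argument at every Reynolds number.

A general domain has no rotational symmetry, but their multiplier has a meaning which does not need one. If $v=\nabla^\perp\phi$, then $x^\perp\cdot\nabla v-v^\perp=\nabla^\perp\partial_\theta\phi$, where $\theta$ is the polar angle. To first order in $v$, the function $\partial_\theta\phi$ is the angle from $x^\perp/|x|^2$ to $x^\perp/|x|^2+v$. We therefore test the \emph{nonlinear} equation, near the walls, with
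\[
\nabla^\perp\sigma\,,\qquad \sigma:=\text{the angle from $P^\nu$ to $u^\nu$}.
\]
The inertial term gives $\int|u|^2|\nabla\sigma|^2$, and the viscous term cancels at top order. This is Proposition \ref{key}. It bounds the solution in $H^2$, at the scale of the boundary layer, by quantities that pass to the limit $\nu\to0$. The limit obeys a maximum principle, and condition \eqref{C} then keeps the velocity in the layer away from zero. Existence follows by the Leray--Schauder degree. We never construct an approximate solution, and we do not need the limiting boundary layer to be nondegenerate.

Other ingredients also have earlier sources. A linear multiplier of the same kind underlies the positivity estimate of \cite{GN,Iy}. The elliptic equation for the flow angle was used for the Euler equations by Hamel and Nadirashvili \cite{HN}. Lemma \ref{conf} is a quantitative form of Batchelor's argument. Its proof combines Widman's hole filling \cite{Wi} with a Poincar\'e inequality for solutions of the type used by Struwe \cite{St}. The maximum principle in von Mises variables is classical; see \cite{OS}.

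Our second result describes the boundary layers. Let $s$ be the arclength along $\partial D$ in the direction $\bt$, and let $Q=\partial D\times(0,\infty)$, with variables $(s,\eta)$. Given $P\in\E$, $U=U_P$, and $\kappa_\infty\in\R$, the Prandtl system in von Mises form reads
\begin{equation}\label{Pr}
\left\{\begin{aligned}
&\partial_sq=\rho^2V\partial_\eta^2q+2\rho^{-3}(\partial_s\rho)(\Theta^2-\kappa_\infty^2)\,,\qquad q=V^2-U^2\,,\\
&\partial_s\Theta=\rho^2\partial_\eta(V\partial_\eta\Theta)\,,\qquad (V,\Theta)|_{\eta=0}=(g,h)\,.
\end{aligned}\right.
\end{equation}
Here $\rho$ is evaluated on the wall. We require $V$ to be H\"older continuous and to lie between two positive constants, and $\Theta$ to be bounded. We also require $\Theta-\kappa_\infty$ and $\partial_\eta\Theta$ to belong to $L^2(Q)$, and
\[
q\in\mathcal W:=\{q\mid q,\ \partial_sq,\ \partial_\eta^2q\in L^2(Q)\}.
\]
The associated velocity profile is
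\begin{equation}\label{uBL}
u_{\rm BL}(s,y):=V(s,\eta)-U(s)\,,\qquad y=\int_0^\eta\frac{\dd\eta'}{\rho V(s,\eta')}\,.
\end{equation}
Below, $\chi(r)$ is a smooth cutoff which equals $1$ near the walls.

\begin{theorem}\label{thm2}
Fix $g$ and $h$ as in Theorem \ref{thm1}, and consider the solutions constructed in its proof. Every sequence $\nu\to0$ has a subsequence along which $P^\nu\to P$, $\kappa^\nu\to\kappa_\infty$, and
\begin{equation}\label{expansion}
\Big\|u^\nu-P-\chi(r)\,u_{\rm BL}\Big(s,\frac r{\sqrt\nu}\Big)\bt\Big\|_{L^\infty(D)}\to0\,,
\end{equation}
where $u_{\rm BL}$ comes from a solution of \eqref{Pr} and decays exponentially in $y$.
\end{theorem}

For data close to those of a Batchelor flow, the limit is unique. It is selected by one Feynman--Lagerstrom relation on each wall.

\begin{theorem}\label{thm3}
Let $P_*\in\E$ with $U_*>0$, let $g=U_*+\varepsilon\tilde g$ with $\tilde g$ smooth, and let $h$ be constant. If $|\varepsilon|$ is small enough, the solutions can be chosen so that \eqref{expansion} holds as $\nu\to0$ without passing to a subsequence. Moreover $P=P_*+O(\varepsilon)$ and
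\begin{equation}\label{FL}
\int_{\Sigma_k}\rho^2\,U_P\,(g^2-U_P^2)\dd s=O(\varepsilon^2)\,,\qquad k=0,\dots,N.
\end{equation}
If $\rho=1$, $N=0$, and $\rot P_*=1$, then $P$ and the boundary layer are those of \cite[Theorem 3]{DIN}.
\end{theorem}

The last statement gives \cite[Conjecture 1]{DIN} as a special case, without the single eddy hypothesis. We do not claim uniqueness for \eqref{NS}. Wall speeds with zeros, domains that meet the axis, and nonconstant $h$ when $N\ge1$ are not treated.

Section \ref{sec2} fixes notation and collects elementary facts. Section \ref{sec3} contains the a priori estimates and the passage to the limit. The theorems are proved in Section \ref{sec4}. The appendices deal with the linear boundary layer equation and with Proposition \ref{examples}.

\section{Preliminaries}\label{sec2}

\subsection{Coordinates near the walls}

Put $\delta=\sqrt\nu$, $y=r/\delta$, and $D_l=\{x\in D\mid r<l\}$. We take $\ell>0$ so small that $(s,r)$ are smooth coordinates on $\overline{D_{2\ell}}$. We call $D_\ell$ the collar and $D\setminus\overline{D_\ell}$ the core. The core is smooth and connected. In the collar we set $\bn=\nabla r$, extend $\bt$ independently of $r$, and write $u_t=u\cdot\bt$. Then $\dd x=J\dd s\dd r$ and $\nabla s=\bt/J$, where $J$ is smooth, positive, and equal to $1$ on $\partial D$. The cutoff $\chi$ equals $1$ for $r\le\ell/2$ and $0$ for $r\ge3\ell/4$.

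Norms adapted to a layer of thickness $\delta$ are
\[
[f]_p:=\delta^{-1/p}\|f\|_{L^p(D)}\,,\qquad [f]_{p,l}:=\delta^{-1/p}\|f\|_{L^p(D_l)}\,.
\]
The Gagliardo--Nirenberg inequality $\|\nabla v\|_{L^4}^2\le C\|v\|_{L^\infty}\|v\|_{H^2}$ on $D$ becomes
\begin{equation}\label{GNi}
[\delta\nabla v]_4^2\le C\|v\|_{L^\infty}\,\delta^{\frac32}\|v\|_{H^2}\,.
\end{equation}

Given $M\ge1$, we shall consider smooth fields $u$, tangent to $\partial D$, such that
\begin{equation}\label{H}
\dv(\rho u)=0\ \text{ in }D,\qquad |u|\le M\ \text{ and }\ u_t\ge M^{-1}\ \text{ in }\overline{D_\ell}\,.
\end{equation}
For such a field put $\psi=\int_0^r\rho u_t\dd r'$ and $\eta=\psi/\delta$ in the collar. On each component of the collar, $\psi$ is a stream function of $\rho u$ up to sign. Hence $u\cdot\nabla\psi=0$, and $\eta$ is comparable to $y$. For a small constant $c_1$, the von Mises variables $(s,\eta)$ identify $Q_\delta:=\partial D\times(0,c_1/\delta)$ with a set that contains some fixed $D_l$ and is contained in $D_{\ell/2}$. In these variables
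\begin{equation}\label{vM}
\partial_s=\frac J{u_t}\,u\cdot\nabla\,,\qquad \partial_\eta=\frac\delta{\rho u_t}\,\partial_r\,,\qquad \frac{\dd x}\delta=\frac J{\rho u_t}\dd s\dd\eta\,.
\end{equation}

\subsection{The flow angle}

If $v=|v|(\cos\vartheta,\sin\vartheta)$ is smooth and has no zero, a direct computation gives
\begin{equation}\label{angle1}
v\cdot\nabla v=|v|^2\nabla^\perp\vartheta+(\dv v)\,v=\tfrac12\nabla|v|^2+(\rot v)\,v^\perp\,.
\end{equation}
Comparing the two expressions, we obtain
\begin{equation}\label{angle2}
\nabla\vartheta+\nabla^\perp\log|v|=|v|^{-2}\big((\rot v)\,v+(\dv v)\,v^\perp\big)\,.
\end{equation}

\subsection{Batchelor flows}

An element of $\E$ has the form $P=\rho^{-1}\nabla^\perp\psi_P$, where $\psi_P$ is constant on each wall and $\dv(\rho^{-1}\nabla\psi_P)=c_P\,\rho$ for a constant $c_P$. The fields $P\cdot\nabla P=\nabla(\frac12|P|^2-c_P\psi_P)$ and $LP=2c_P\nabla^\perp\rho$ are gradients, the second because it is constant. Hence $P$, with any constant $\Gamma$, solves \eqref{NS} with its own boundary values for every $\nu$. We fix a norm $\|\cdot\|$ on $\E$.

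\begin{lemma}\label{hopf}
There is $C$ such that $\|P\|\le C\max_k\min_{\Sigma_k}|U_P|$ for all $P\in\E$.
\end{lemma}

\begin{proof}
Let $P\ne0$. Changing its sign if necessary, we may assume $c_P\ge0$. Then $\psi_P$ attains its maximum on some wall, and hence at every point of that wall. By Hopf's lemma, $U_P$ has no zero there. So the right-hand side is positive for $P\neq0$. It is also continuous and homogeneous of degree one on the finite-dimensional space $\E$.
\end{proof}

\subsection{The linear boundary layer equation}

By the parabolic Sobolev embedding in one space dimension, every $q\in\mathcal W$ is continuous on $\overline Q$, tends to zero as $\eta\to\infty$, and satisfies $\|q\|_{L^\infty}\le C\|q\|_{\mathcal W}$. The next lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{par}
Let $\mathsf a$ be H\"older continuous on $\overline Q$ and lie between two positive constants. Let $q\in\mathcal W$ solve $\partial_sq=\mathsf a\,\partial_\eta^2q+S$, with $q_0:=q|_{\eta=0}\in C^1$.

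\noindent{\rm(i)} With a constant depending only on $\partial D$ and on the two bounds for $\mathsf a$,
\[
\|\partial_sq\|_{L^2}^2+\|\partial_\eta^2q\|_{L^2}^2\le C\big(\|S\|_{L^2}^2+\|q_0\|_{C^1}^2+\|q_0\|_{C^1}\|q\|_{L^\infty}\big)\,.
\]
{\rm(ii)} If $S=0$, then $\min_{\Sigma_k}q_0\le q\le\max_{\Sigma_k}q_0$ on $\Sigma_k\times(0,\infty)$. In particular $q_0$ has a zero on every wall.
\end{lemma}

\section{Analysis of the forced system}\label{sec3}

In this section we regard the centrifugal term as a given force. Constants depend only on $D$, $\rho$, $M$, and $\ell$, unless stated otherwise. A further parameter $K$ will appear, and all statements are made for $\nu$ small enough. \emph{The threshold for $\nu$ may depend on $K$, but the constants do not.}

\subsection{Confinement of the vorticity and of the swirl}

We denote by $\bar\zeta$ the mean of a function $\zeta$ over the core.

\begin{lemma}\label{conf}
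Let $u$ satisfy \eqref{H}, let $b=\rho u\pm2\nu\nabla\rho$, and let $c_0>0$. Suppose that $\zeta\in H^1(D)$ and $G\in L^2(D)^2$ satisfy
\begin{equation}\label{weak}
\int_D(\nu\rho\nabla\zeta-\zeta b-G)\cdot\nabla\varphi\dd x=0
\end{equation}
for every $\varphi\in H^1(D)$ which is constant on each wall. Then, with $c$ and $C$ depending also on $c_0$,
\[
[e^{cy}(\zeta-\bar\zeta)]_2+[e^{cy}\delta\nabla\zeta]_2+\|\zeta-\bar\zeta\|_{L^2(\partial D)}\le C\big([\delta\nabla\zeta]_2+\delta^{-1}[e^{c_0y}G]_2\big)\,.
\]
\end{lemma}

\begin{proof}
Since $\nabla\rho$ is a constant vector, $b$ is divergence free, and in the collar there is a function $\Psi=\psi+O(\nu)$ such that
\[
b\cdot\nabla\Psi=0\,,\qquad \partial_r\Psi=b\cdot\bt\ge c\,,\qquad|\nabla\Psi|\le C\,.
\]
For integers $1\le i\le c/\delta$, the set $\{i\delta<\Psi<(i+1)\delta\}$ consists of $N+1$ closed bands. Their width is comparable to $\delta$, and on them $y$ is comparable to $i$.

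We first show that on each such band $\Pi$ there is a constant $\zeta_\Pi$ with
\begin{equation}\label{poinc}
\|\zeta-\zeta_\Pi\|_{L^2(\Pi)}\le C\delta I_\Pi\,,\qquad I_\Pi:=\|\nabla\zeta\|_{L^2(\Pi)}+\nu^{-1}\|G\|_{L^2(\Pi)}\,.
\end{equation}
Fix a nonnegative $\Upsilon\in C_0^\infty(0,1)$ with integral $1$, and set
\[
\hat\zeta(s)=\delta^{-1}\int\zeta\,\Upsilon(\Psi/\delta-i)\,\partial_r\Psi\dd r\,.
\]
This is an average of $\zeta$ across the band, so $\|\zeta-\hat\zeta\|_{L^2(\Pi)}\le C\delta\|\nabla\zeta\|_{L^2(\Pi)}$. Take $\varphi=\Upsilon(\Psi/\delta-i)\gamma(s)$ on $\Pi$, and $\varphi=0$ elsewhere. Then
\[
\int\zeta\,b\cdot\nabla\varphi\dd x=\delta\int\hat\zeta\,\gamma'\dd s\,,\qquad \|\nabla\varphi\|_{L^2}\le C\delta^{-\frac12}\|\gamma\|_{H^1}\,.
\]
Hence \eqref{weak} gives $|\int\hat\zeta\gamma'\dd s|\le C\delta^{1/2}I_\Pi\|\gamma\|_{H^1}$. Let $\zeta_\Pi$ be the mean of $\hat\zeta$, and choose $\gamma$ of mean zero with $\gamma'=\hat\zeta-\zeta_\Pi$. We obtain $\|\hat\zeta-\zeta_\Pi\|_{L^2({\rm d}s)}\le C\delta^{1/2}I_\Pi$, and \eqref{poinc} follows.

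Next let $D^i$ be the union of the closed core and of $\{\Psi>i\delta\}$, and let $E_i=\|\nabla\zeta\|^2_{L^2(D^i)}$. Put $\chi_i=\min\{1,(\Psi/\delta-i)_+\}$ in the collar and $\chi_i=1$ in the core. We take $\varphi=\zeta$ in the core, and $\varphi=\zeta_\Pi+\chi_i(\zeta-\zeta_\Pi)$ in the component of the collar that contains the band $\Pi$. The field $\chi_ib$ is divergence free and compactly supported, so
\[
\int\zeta\,b\cdot\nabla\varphi\dd x=\frac12\int\chi_ib\cdot\nabla\zeta^2\dd x=0\,.
\]
This is the reason why no information on $u$ in the core is needed. From \eqref{weak}, \eqref{poinc}, and $|\nabla\chi_i|\le C/\delta$ we get
\[
E_{i+1}\le C(E_i-E_{i+1})+C\nu^{-2}\|G\|_{L^2(D^i)}^2\,.
\]
Let $I=\|\nabla\zeta\|_{L^2}+\nu^{-1}\|e^{c_0y}G\|_{L^2}$. Then $E_{i+1}\le\frac C{C+1}E_i+Ce^{-ci}I^2$, and therefore $E_i\le Ce^{-ci}I^2$ with a smaller $c$. Since $y\le C/\delta$ throughout $D$, a further reduction of $c$ gives $\|e^{cy}\nabla\zeta\|_{L^2}\le CI$.

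Poincar\'e's inequality now bounds the $H^1$ norm of $\zeta-\bar\zeta$ on the core by $Ce^{-c\ell/\delta}I$. Integrating along the normals from $r=\ell$, we find
\[
\|(\zeta-\bar\zeta)(\cdot,r)\|_{L^2({\rm d}s)}\le C\delta^{\frac12}e^{-cy/2}I\,,\qquad 0\le r\le\ell\,.
\]
The lemma follows after a last reduction of $c$.
\end{proof}

\begin{lemma}\label{swirl}
Let $u$ satisfy \eqref{H}. Let $\Gamma$ solve the second line of \eqref{NS} with smooth boundary value $h$, where $h=\kappa$ if $N\ge1$. Put $\beta=\|h-\kappa\|_{C^1}$. Then $|\Gamma-\kappa|\le\beta$, and there is a constant $c_0>0$ such that
\begin{equation}\label{sw}
[e^{c_0y}(\Gamma-\bar\Gamma)]_2+[e^{c_0y}\delta\nabla\Gamma]_2\le C\beta\,.
\end{equation}
\end{lemma}

\begin{proof}
The first bound is the maximum principle, and it settles the case $N\ge1$. Let $N=0$ and $b=\rho u+2\nu\nabla\rho$. The function $\Lambda=(h(s)-\kappa)(1-\eta)_+$ is supported in a set of area $O(\delta)$. It satisfies $|\nabla\Lambda|\le C\beta/\delta$, and $|b\cdot\nabla\Lambda|\le C\beta$ because $u\cdot\nabla\eta=0$. Testing the equation with $\Gamma-\kappa-\Lambda\in H_0^1(D)$ gives
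\[
\nu\int\rho\nabla\Gamma\cdot\nabla(\Gamma-\Lambda)\dd x=-\int(\Gamma-\kappa-\Lambda)\,b\cdot\nabla\Lambda\dd x\le C\beta^2\delta\,.
\]
Hence $[\delta\nabla\Gamma]_2\le C\beta$. As there is only one wall, $\Gamma$ satisfies \eqref{weak} with $G=0$, and Lemma \ref{conf} applies.
\end{proof}

From now on $c_0$ is the constant in \eqref{sw}. The forced system is
\begin{equation}\label{F}
u\cdot\nabla u+\nabla p-\nu Lu=F\ \text{ in }D,\qquad u=g\,\bt\ \text{ on }\partial D .
\end{equation}
We set
\[
\xi:=\rho^{-1}\rot u\,,\qquad A:=[\nu\nabla\xi]_2\,,\qquad B:=[e^{c_0y}F]_2\,.
\]
A \emph{$K$-solution} is a smooth solution of \eqref{F} that satisfies \eqref{H}, $\|g\|_{C^2}\le M$, $A\le K$, and $B\le1$.

Given a $K$-solution, put $w=\rho(\xi-\bar\xi)$ and $W=\delta w$. Define $\phi$, $z$, and $P$ by
\[
\dv(\rho^{-1}\nabla\phi)=w\,,\quad\phi|_{\partial D}=0\,,\qquad z=\rho^{-1}\nabla^\perp\phi\,,\qquad P=u-z\,.
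\]
Then $\rot z=w$ and $P\in\E$. We also write
\[
U=U_P\,,\qquad m:=\|g-U\|_{C^2(\partial D)}\,,\qquad a:=A+B+m\,.
\]

\begin{lemma}\label{dec}
There is $\mu>0$ such that every $K$-solution satisfies
\begin{align}
[e^{cy}W]_2+[e^{cy}\delta\nabla W]_2+\|W\|_{L^2(\partial D)}&\le C(A+B)\,,\label{d1}\\
[z]_2+\delta^{\frac12}\|z\|_{H^1}&\le C[(1+y)W]_2\,,\label{d2}\\
[(1+y)^\mu z]_2+\delta^{\frac32}\|z\|_{H^2}+\|z\|_{L^2(\partial D)}&\le C(A+B)\,,\label{d3}\\
\|z\|_{L^\infty(D\setminus D_l)}&\le C_l\,\delta(A+B)\quad\text{for each }l>0\,.\label{d4}
\end{align}
Moreover $\|P\|+\|z\|_{L^\infty}+m\le C$, and $P\cdot\bt\ge(2M)^{-1}$ in $D_\ell$.
\end{lemma}

\begin{proof}
Multiply \eqref{F} by $\nabla^\perp\varphi$, where $\varphi$ is constant on each wall. Gradients drop out, and $Lu=(\rho\nabla\xi+2\xi\nabla\rho)^\perp$. We obtain \eqref{weak} with $\zeta=\delta\xi$, $b=\rho u-2\nu\nabla\rho$, and $G=\delta F^\perp$. This proves \eqref{d1}.

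The weight $\varpi=(1+y)^\mu$ satisfies $|\nabla\varpi|\le\mu\varpi/r$, and
\[
\int\rho^{-1}\big(|\nabla(\varpi\phi)|^2-\phi^2|\nabla\varpi|^2\big)\dd x=-\int\varpi^2w\phi\dd x\,.
\]
Hardy's inequality gives $\|\varpi\phi/r\|_{L^2}\le C\|\nabla(\varpi\phi)\|_{L^2}$. For small $\mu\ge0$ it follows that $[\varpi z]_2\le C[\varpi yW]_2$. We also have the elliptic estimates $\|z\|_{H^{n+1}}\le C\|w\|_{H^n}$ for $n=0,1$, and the trace inequality $\|z\|_{L^2(\partial D)}^2\le C\|z\|_{L^2}\|z\|_{H^1}$. Together these give \eqref{d2} and \eqref{d3}.

By duality, $\|\phi\|_{L^1}\le C\|rw\|_{L^1}\le C\delta(A+B)$. By \eqref{d1}, $w$ is exponentially small in $H^1(D\setminus\overline{D_{l/2}})$. Interior estimates then give \eqref{d4}.

Finally, $\|u-P\|_{L^2}\le C\delta^{1/2}(K+1)$, and the $L^2(D_\ell)$ norm is a norm on $\E$ by Lemma \ref{hopf}. For small $\nu$, \eqref{H} therefore gives $\|P\|\le C$. The bounds for $m$ and $\|z\|_{L^\infty}$ follow. Since $P$ is uniformly Lipschitz, an inequality $P\cdot\bt<(2M)^{-1}$ at one point of $D_\ell$ would imply $\|u-P\|_{L^2}\ge c$. This is false for small $\nu$.
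\end{proof}

\subsection{The coercive estimate}

We set
\begin{equation}\label{deff}
f:=u\cdot\nabla u-P\cdot\nabla P-\bar\xi\rho z^\perp=\tfrac12\nabla(|u|^2-|P|^2)+wu^\perp\,.
\end{equation}
Since $\rho z^\perp=-\nabla\phi$, there is a pressure $\pi$ such that
\begin{equation}\label{eqz}
f+\nabla\pi=\nu Lz+F\,,\qquad Lz=\nabla^\perp w+w\nabla^\perp\log\rho\,.
\end{equation}
In the collar both $u$ and $P$ make an acute angle with $\bt$. The oriented angle $\sigma$ from $P$ to $u$ is therefore a smooth single-valued function there. It vanishes on $\partial D$, and $|\sigma|\le C|z|$.

\begin{proposition}\label{key}
Every $K$-solution satisfies
\begin{align}
A&\le C\big([W]_4+[W]_4^2+B+m\big)\,,\label{k1}\\
[\nabla\sigma]_{2,\ell/2}+[f]_{2,\ell/2}+[\nabla\pi]_{2,\ell/2}&\le Ca\,,\label{k2}\\
\|z\|_{L^\infty(D)}+\|z\|_{C^{1/8}(\overline{Q_\delta})}&\le Ca\,.\label{k3}
\end{align}
The H\"older norm is taken in the variables $(s,\eta)$.
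\end{proposition}

\begin{proof}
(Equations for $\sigma$) We apply \eqref{angle1} and \eqref{angle2} to $u$ and to $P$, and subtract. For both fields $\dv v=-v\cdot\nabla\rho/\rho$, which contains no derivative of $v$. In the collar we get
\begin{equation}\label{fs}
f=|u|^2\nabla^\perp\sigma+O(|z|)\,,\qquad \nabla\sigma+\nabla^\perp\log\frac{|u|}{|P|}=w\,{\bf e}+\mathcal R\,,\qquad {\bf e}:=\frac u{|u|^2}\,.
\end{equation}
Here $\mathcal R$ is the difference of the values at $v=u$ and $v=P$ of
\[
|v|^{-2}\big(\bar\xi\rho\,v-\rho^{-1}(v\cdot\nabla\rho)\,v^\perp\big)\,.
\]
The segment from $P$ to $u$ stays away from zero, so $|\nabla\mathcal R|\le C(|z|+|\nabla z|)$. Taking the divergence in \eqref{fs} gives
\begin{equation}\label{laps}
\Delta\sigma=\dv(w\,{\bf e})+O(|z|+|\nabla z|)\,.
\end{equation}
Since $u\cdot\nabla|u|^2=2u\cdot(u\cdot\nabla u)$, the first identity in \eqref{fs} also yields
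\begin{equation}\label{dive}
|\dv{\bf e}|\le C(1+|\nabla\sigma|)\,.
\end{equation}
On the walls $f\cdot\bt=\frac12(g^2-U^2)'$ and $|z|\le m$. Hence $|\partial_r\sigma|\le Cm$ on $\partial D$.

\smallskip
\noindent(The multiplier) We multiply \eqref{eqz} by $\nabla^\perp(\chi^2\sigma)$. The pressure disappears because $\chi^2\sigma\in H^1_0(D)$. By \eqref{fs},
\begin{equation}\label{m1}
\int\chi^2|u|^2|\nabla\sigma|^2\le\nu\int\nabla w\cdot\nabla(\chi^2\sigma)+C\int(|z|+\nu|w|+|F|)(\chi|\nabla\sigma|+|z|)\,.
\end{equation}
In the viscous term we integrate by parts:
\[
\int\nabla w\cdot\nabla(\chi^2\sigma)=-\int w\,\Delta(\chi^2\sigma)-\int_{\partial D}w\,\partial_r\sigma\dd s\,.
\]
We then insert \eqref{laps}. Since ${\bf e}$ is tangent to the walls, the derivative of $w$ can be removed:
\[
\int\chi^2w\dv(w\,{\bf e})=\frac12\int\chi^2w^2\dv{\bf e}-\frac12\int w^2\,{\bf e}\cdot\nabla\chi^2\,.
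\]
By \eqref{dive} and $\nu w^2=W^2$, the viscous term in \eqref{m1} is thus at most
\[
C\int W^2(1+\chi|\nabla\sigma|)+C\nu\int|w|\big(|z|+|\nabla z|+\chi|\nabla\sigma|\big)+C\delta m\|W\|_{L^2(\partial D)}\,.
\]
We divide by $\delta$, and use Young's inequality, \eqref{d1}, and \eqref{d2}. The result is
\begin{equation}\label{m2}
[\nabla\sigma]_{2,\ell/2}+[f]_{2,\ell/2}\le C\Big([(1+y)W]_2+[W]_4^2+B+\sqrt{m(A+B)}\Big)\,.
\end{equation}
By \eqref{GNi} and Lemma \ref{dec} we have $[W]_4^2\le C(A+B)$. Now \eqref{k2} follows from \eqref{m2}, \eqref{d1}, and \eqref{eqz}.

\smallskip
\noindent(The viscous estimate and interpolation) We regard \eqref{eqz} as a Stokes system for $z$, with boundary value $(g-U)\bt$. In the axisymmetric case this is the three-dimensional Stokes system. The local $H^2$ estimate up to the boundary \cite[Chapter IV]{Ga} reads
\[
\nu\|z\|_{H^2(D_{\ell/4})}\le C\big(\|F-f\|_{L^2(D_{\ell/2})}+\nu\|z\|_{H^1(D_{\ell/2})}+\nu\|z\|_{H^{3/2}(\partial D)}\big)\,.
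\]
Outside $D_{\ell/4}$ we use \eqref{d1}. Altogether
\[
A\le C\big([f]_{2,\ell/2}+B+m+\delta A\big)\,.
\]
By H\"older's inequality and \eqref{d1},
\[
[(1+y)W]_2\le[W]_4^{\frac23}\,[(1+y)^3W]_1^{\frac13}\le C[W]_4^{\frac23}(A+B)^{\frac13}\,.
\]
Inserting these bounds and \eqref{m2}, and using Young's inequality, we obtain \eqref{k1}.

\smallskip
\noindent(H\"older continuity) By \eqref{deff}, $u\cdot\nabla z=f+O(|z|)$. Therefore \eqref{vM}, \eqref{k2}, \eqref{d3}, and \eqref{GNi} give
\[
\|z\|_{L^2(Q_\delta)}+\|\partial_sz\|_{L^2(Q_\delta)}\le Ca\,,\qquad\|\partial_\eta z\|_{L^4(Q_\delta)}^2\le Ca\|z\|_{L^\infty(D)}\,.
\]
Consider a rectangle with side $l^2$ in $s$ and side $l\le1$ in $\eta$. By Poincar\'e's inequality, the mean oscillation of $z$ on it is at most $C(l^{1/2}\|\partial_sz\|_{L^2}+l^{1/4}\|\partial_\eta z\|_{L^4})$. Campanato's criterion, for the parabolic distance, yields
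\[
\|z\|_{C^{1/8}(\overline{Q_\delta})}\le C\big(a+(a\|z\|_{L^\infty(D)})^{\frac12}\big)\,.
\]
Together with \eqref{d4} and Young's inequality, this proves \eqref{k3}.
\end{proof}

\subsection{Analysis in the limit $\nu\to0$}

In this subsection $u_j$ is a sequence of $K$-solutions with $\nu_j\to0$ and $g_j\to g$ in $C^2$. Each $u_j$ is read in its own von Mises variables. We allow a normalization $\lambda_j$, which will equal $1$ except in Subsection \ref{iso}.

\begin{proposition}\label{lim}
Let $\lambda_j>0$ be such that $a_j/\lambda_j$ is bounded. Along a subsequence, $a_j/\lambda_j\to a_\infty$, $P_j\to P$, and there are H\"older continuous functions $V$ and $Z$ on $\overline Q$, with $M^{-1}\le V\le M$, such that the following holds. We write $U=U_P$.

\noindent{\rm(i)} $u_j\to V\bt$ locally uniformly on $\overline Q$. Moreover $\sup_{Q_{\delta_j}}|z_j/\lambda_j-Z\bt|\to0$, and $z_j/\lambda_j\to0$ uniformly on the rest of $D$.

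\noindent{\rm(ii)} The function $q=(V+U)Z$ belongs to $\mathcal W$ and satisfies
\begin{equation}\label{limeq}
\partial_sq=\rho^2V\partial_\eta^2q+S\,,\qquad\|e^{c\eta}q\|_{L^\infty}+\|e^{c\eta}\partial_\eta^2q\|_{L^2}\le Ca_\infty\,,
\end{equation}
where $S$ is the weak limit of $2F_j\cdot\bt/\lambda_j$.

\noindent{\rm(iii)} If $\lambda_j=1$, then $Z=V-U$, $V|_{\eta=0}=g$, and \eqref{expansion} holds for $u_j$.
\end{proposition}

\begin{proof}
By \eqref{k3}, we may assume that $z_j/\lambda_j$ converges locally uniformly on $\overline Q$. The weighted bound in \eqref{d3}, combined with \eqref{k3}, shows that $z_j/\lambda_j$ is small for large $\eta$, uniformly in $j$. Outside $Q_{\delta_j}$ we use \eqref{d4}.

By \eqref{k2}, $\|\partial_\eta\sigma_j\|_{L^2}\le C\delta_ja_j$. Since $\sigma_j=0$ at $\eta=0$, it follows that $\sigma_j/\lambda_j\to0$ in $L^2_{loc}$. Now $z_j\cdot P_j^\perp=|u_j||P_j|\sin\sigma_j$, and $P_j\to U\bt$ locally uniformly on $\overline Q$, with $U\ge(2M)^{-1}$. Hence the limit of $z_j/\lambda_j$ is parallel to $\bt$. The same argument applies to $z_j$ itself, because $a_j$ is bounded. This proves (i).

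For (ii) we work near one wall and assume $\bt=\bn^\perp$. If $\bt=-\bn^\perp$, replace $W$ by $-W$ in what follows. The functions
\[
q_j:=(|u_j|^2-|P_j|^2)/\lambda_j=z_j\cdot(u_j+P_j)/\lambda_j
\]
converge to $q$ locally uniformly. By \eqref{d1}, we may assume that $W_j/\lambda_j$ and its $\eta$-derivative converge weakly, and the limit $W_\infty$ satisfies
\[
\|e^{c\eta}W_\infty\|_{L^2}+\|e^{c\eta}\partial_\eta W_\infty\|_{L^2}\le Ca_\infty\,.
\]
The normal component of \eqref{deff} is
\[
\frac\rho2\,\partial_\eta q_j-\frac{W_j}{\lambda_j}=\frac{\delta_j\,f_j\cdot\bn}{\lambda_j\,u_{j,t}}\,,
\]
and the right-hand side tends to zero in $L^2$ by \eqref{k2}. Hence $W_\infty=\frac\rho2\partial_\eta q$. This gives the weighted bound for $\partial_\eta^2q$. Integrating from $\eta=\infty$ we also get $\|e^{c\eta}Z\|_{L^2}\le Ca_\infty$. Interpolation with $\|Z\|_{C^{1/8}}\le Ca_\infty$ gives the pointwise bound in \eqref{limeq}, with a smaller $c$.

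Next we take the scalar product of \eqref{eqz} with $Ju_j/u_{j,t}$:
\begin{equation}\label{stream}
\frac12\partial_sq_j+\frac{\partial_s\pi_j}{\lambda_j}=\frac{Ju_j}{u_{j,t}}\cdot\frac{\delta_j\nabla^\perp W_j+\delta_jW_j\nabla^\perp\log\rho+F_j}{\lambda_j}\,.
\end{equation}
On the right, the first factor tends to $\bt$ locally uniformly, and the second is bounded in $L^2(Q_{\delta_j})$. Also $\bt\cdot\delta_j\nabla^\perp W_j=\rho u_{j,t}\partial_\eta W_j$. So the right-hand side converges weakly to $\rho V\partial_\eta W_\infty+S/2$.

By \eqref{k2} and \eqref{vM}, $\partial_s\pi_j/\lambda_j$ is bounded in $L^2(Q_{\delta_j})$, while $\partial_\eta\pi_j/\lambda_j$ tends to zero in this norm. Any weak limit of $\partial_s\pi_j/\lambda_j$ is therefore in $L^2(Q)$ and independent of $\eta$, so it is zero. Thus \eqref{stream} gives the equation in \eqref{limeq}, and $q\in\mathcal W$.

For (iii), note that $y=\int_0^\eta(\rho u_{j,t})^{-1}\dd\eta'$. These changes of variable converge locally uniformly to the one in \eqref{uBL}, so \eqref{expansion} follows from (i).
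\end{proof}

The next proposition improves the bounds which define a $K$-solution.

\begin{proposition}\label{imp}
In Proposition \ref{lim}, let $\lambda_j=1$ and suppose that $B_j\to0$. Then $P$ matches $g$, and on $\Sigma_k\times(0,\infty)$
\begin{equation}\label{Vb}
\min_{\Sigma_k}U^2+\min_{\Sigma_k}(g^2-U^2)\le V^2\le\max_{\Sigma_k}U^2+\max_{\Sigma_k}(g^2-U^2)\,.
\end{equation}
Moreover, with a constant $K_0$ independent of $K$,
\begin{equation}\label{Ab}
\limsup_{j\to\infty}A_j\le C\|g-U\|_{C^2}\le K_0\,.
\end{equation}
\end{proposition}

\begin{proof}
Here $S=0$, $q=V^2-U^2$, and $q_0=g^2-U^2$, with $g$ and $U$ positive. The first two assertions are thus Lemma \ref{par}(ii). Put $m=\|g-U\|_{C^2}=\lim m_j$. Both parts of Lemma \ref{par} together give $\|q\|_{L^\infty}+\|\partial_\eta^2q\|_{L^2}\le Cm$. By \eqref{uBL},
\[
\partial_yu_{\rm BL}=\tfrac12\rho\,\partial_\eta q\,,\qquad \partial_y^2u_{\rm BL}=\tfrac12\rho^2V\partial_\eta^2q\,.
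\]
So $u_{\rm BL}$ is uniformly continuous, belongs to $L^2_sH^2_y$, and satisfies $\|u_{\rm BL}\|_{L^\infty}+\|\partial_y^2u_{\rm BL}\|_{L^2}\le Cm$.

Given $\epsilon>0$, let $u^\epsilon_{\rm BL}$ be a mollification of $u_{\rm BL}$ in $s$ which is uniformly within $\epsilon$ of $u_{\rm BL}$. Put $v_j=\chi(r)u^\epsilon_{\rm BL}(s,r/\delta_j)\bt$. In $\delta_j^{3/2}\|v_j\|_{H^2}$, every term except the one containing $\partial_y^2u^\epsilon_{\rm BL}$ carries a positive power of $\delta_j$. Using \eqref{expansion} as well, we find
\[
\|v_j\|_{L^\infty}\le Cm\,,\qquad\limsup\delta_j^{\frac32}\|v_j\|_{H^2}\le Cm\,,\qquad\limsup\|z_j-v_j\|_{L^\infty}\le\epsilon\,.
\]
We apply \eqref{GNi} to $v_j$ and to $z_j-v_j$, and use \eqref{d3}. This gives
\[
\limsup\,[W_j]_4^2\le Cm^2+C(K+1)\epsilon\,.
\]
Letting $\epsilon\to0$ removes $K$ from the estimate. Since $m\le C$, \eqref{Ab} now follows from \eqref{k1}.
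\end{proof}

\section{The nonlinear problem}\label{sec4}

Let $g$ be admissible. By Lemma \ref{hopf}, the set of pairs $(\tau,P)\in[0,1]\times\E$ such that $P$ matches $g_\tau$ is compact. It contains $(0,P_*)$. In view of \eqref{C}, we can choose first $M$ large and then $\ell$ small so that the following holds for all such pairs:
\begin{equation}\label{choice}
\begin{gathered}
\|g_\tau\|_{C^2}\le M\,,\qquad |P|\le M/2\ \text{ and }\ P\cdot\bt\ge2/M\ \text{ in }\overline{D_\ell}\,,\\
\text{both bounds in \eqref{Vb}, for $g_\tau$ and $U_P$, lie in }[4/M^2,\,M^2/4]\,.
\end{gathered}
\end{equation}
We then fix $K=K_0+1$.

\subsection{Uniqueness and nondegeneracy of the flow $P_*$}\label{iso}

\begin{proposition}\label{end}
The following statements hold for all sufficiently small $\nu$.

\noindent{\rm(i)} A $K$-solution with wall speed $U_*$ and with $B\le\nu A$ is equal to $P_*$.

\noindent{\rm(ii)} The problem
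\[
P_*\cdot\nabla v+v\cdot\nabla P_*+\nabla p=\nu Lv\,,\qquad\dv(\rho v)=0\,,\qquad v|_{\partial D}=0
\]
has no nonzero solution $v\in H^2(D)^2$.
\end{proposition}

\begin{proof}
(i) If $A=0$, then $u\in\E$, and $u=P_*$ by Lemma \ref{hopf}. Suppose then that there are such solutions with $\nu_j\to0$ and $A_j>0$. We apply Proposition \ref{imp}. The limit $P$ matches $U_*$, so $P=P_*$ by Lemma \ref{hopf}. By \eqref{Ab}, $A_j\to0$.

On the walls $z_j=P_*-P_j$. Hence Lemma \ref{hopf} and \eqref{d3} give
\[
m_j\le C\|P_j-P_*\|\le C\|z_j\|_{L^2(\partial D)}\le CA_j\,.
\]
We may therefore apply Proposition \ref{lim} with $\lambda_j=A_j$, and assume that $(P_j-P_*)/A_j\to P'\in\E$. Now $z_j\to0$ uniformly by \eqref{k3}, so $V=U_*$. Also $S=0$ and $q_0=-2U_*U_{P'}$. By Lemma \ref{par}(ii), $U_{P'}$ has a zero on every wall. Lemma \ref{hopf} gives $P'=0$, and then Lemma \ref{par}(ii) gives $q=0$.

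Thus $m_j=o(A_j)$ and $\|z_j\|_{L^\infty}=o(A_j)$. By \eqref{GNi} and \eqref{d3}, $[W_j]_4=o(A_j)$. Then \eqref{k1} reads $A_j=o(A_j)$, a contradiction.

(ii) Let $v\ne0$ be a solution. It is smooth, and it does not belong to $\E$, by Lemma \ref{hopf}. The field $u=P_*+\epsilon v$ solves \eqref{F} with $F=\epsilon^2v\cdot\nabla v$. For this field $A$ is a positive multiple of $\epsilon$, while $B=O(\epsilon^2)$. For small $\epsilon>0$ it is a $K$-solution with $B\le\nu A$, which contradicts (i).
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Let $X$ be the space of fields $u\in H^2(D)^2$ which are tangent to $\partial D$ and satisfy $\dv(\rho u)=0$. For $\tau\in[0,1]$ and $u\in X$, let $\Gamma$ solve the second line of \eqref{NS} with boundary value $h_\tau=\kappa+\tau(h-\kappa)$. Define $T_\tau u=v\in X$ by the Stokes problem
\[
-\nu Lv+\nabla p=\Gamma^2\rho^{-3}\nabla\rho-u\cdot\nabla u\,,\qquad v|_{\partial D}=g_\tau\bt\,.
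\]
The right-hand side depends continuously in $L^2$ on $\tau$ and on $u\in W^{1,4}$, and the embedding $X\subset W^{1,4}$ is compact. Hence $T$ is a compact homotopy. Its fixed points are smooth solutions of \eqref{NS} with data $(g_\tau,h_\tau)$. Consider the bounded open set
\[
\mathcal O_\nu=\big\{u\in X\mid |u|<M\text{ and }u_t>M^{-1}\text{ in }\overline{D_\ell}\,,\ \ A<K\,,\ \ \|u\|_{H^2}<\nu^{-1}\big\}\,.
\]
The field $\bar\Gamma^2\rho^{-3}\nabla\rho$ is a gradient. A fixed point in $\overline{\mathcal O_\nu}$ therefore solves \eqref{F} with
\begin{equation}\label{force}
F=(\Gamma^2-\bar\Gamma^2)\rho^{-3}\nabla\rho\,.
\end{equation}
By Lemma \ref{swirl}, $B\le C(1+|\kappa|)\beta$ when $\beta=\|h-\kappa\|_{C^1}\le1$. For small $\beta$ the fixed point is thus a $K$-solution.

We claim that no $T_\tau$ has a fixed point on $\partial\mathcal O_\nu$ when $\nu$ and $\beta$ are small. Otherwise there are fixed points $u_j\in\partial\mathcal O_{\nu_j}$, with $\nu_j\to0$, $\beta_j\to0$, and $\tau_j\to\tau$. We apply Proposition \ref{imp}. For large $j$ we have $A_j<K$ by \eqref{Ab}. By \eqref{d3},
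\[
\|u_j\|_{H^2}\le C(K+1)\nu_j^{-\frac34}<\nu_j^{-1}\,.
\]
The limit $P$ matches $g_\tau$, so \eqref{choice} applies to it. Let $x_j\in\overline{D_\ell}$ be arbitrary points. Along a subsequence on which $y(x_j)$ is bounded, every limit point of $u_j(x_j)$ has the form $V\bt$, with $2/M\le V\le M/2$ by \eqref{Vb}. Along a subsequence on which $y(x_j)\to\infty$, we have $u_j(x_j)-P(x_j)\to0$ by \eqref{expansion}. Hence $|u_j|<M$ and $u_{j,t}>M^{-1}$ in $\overline{D_\ell}$ for large $j$. So $u_j\in\mathcal O_{\nu_j}$, a contradiction. The claim is proved.

For $\tau=0$ we have $\Gamma=\kappa$, and the centrifugal term is a gradient. By Proposition \ref{end}(i), $P_*$ is the only fixed point of $T_0$ in $\mathcal O_\nu$. By Proposition \ref{end}(ii), $I-T_0'(P_*)$ is injective. The homotopy invariance of the Leray--Schauder degree and the index formula \cite{LS} give
\[
\deg(I-T_1,\mathcal O_\nu,0)=\deg(I-T_0,\mathcal O_\nu,0)=\pm1\,.
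\]
So \eqref{NS} has a solution $u^\nu\in\mathcal O_\nu$. We let $P^\nu$ be the flow $P$ of Lemma \ref{dec}, and put $\kappa^\nu=\overline{\Gamma^\nu}$. The estimates \eqref{t1}--\eqref{t3} and the interior bound follow from Lemmas \ref{swirl} and \ref{dec}. \qed

\subsection{Proof of Theorem \ref{thm2}}

We apply Proposition \ref{lim} with $\lambda_j=1$ and with the force \eqref{force}. This gives \eqref{expansion} and the decay of $u_{\rm BL}$. It remains to pass to the limit in the swirl. By Lemma \ref{swirl}, $\Gamma_j$ is bounded, and $\Gamma_j-\bar\Gamma_j$ and $\delta_j\nabla\Gamma_j$ are bounded in $L^2(Q_{\delta_j})$. We may assume that $\bar\Gamma_j\to\kappa_\infty$.

We test the second line of \eqref{NS} with functions of $(s,\eta)$ and use \eqref{vM}. In the sense of distributions this gives
\[
\partial_s(\Gamma_j-\delta_jY_j)=\partial_\eta H_j+\delta_j\tilde Y_j\,,\qquad H_j=\frac J{u_{j,t}}\,\delta_j\nabla\Gamma_j\cdot\nabla\psi_j\,,
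\]
where $H_j$, $Y_j$, and $\tilde Y_j$ are $O(\delta_j|\nabla\Gamma_j|)$ and hence bounded in $L^2$. On bounded intervals of $\eta$, the Aubin--Lions lemma shows that $\Gamma_j-\delta_jY_j$, and so also $\Gamma_j$, is relatively compact in $L^2_sH^{-1}_\eta$. Since $\Gamma_j$ is bounded in $L^2_sH^1_\eta$ there, a subsequence converges in $L^2_{loc}(\overline Q)$ to a bounded function $\Theta$. It satisfies $\Theta|_{\eta=0}=h$, and $\Theta-\kappa_\infty$ and $\partial_\eta\Theta$ are in $L^2(Q)$.

The tangential component of $\nabla\psi_j$ is $\pm\rho\,u_j\cdot\bn$, which tends to zero locally uniformly. Hence $H_j$ converges weakly to $\rho^2V\partial_\eta\Theta$, and we obtain the second equation of \eqref{Pr}. The strong convergence of $\Gamma_j$ identifies the source in \eqref{limeq} as $S=2\rho^{-3}(\partial_s\rho)(\Theta^2-\kappa_\infty^2)$. This is the first equation. \qed

\subsection{Proof of Theorem \ref{thm3}}

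By Lemma \ref{hopf}, a flow that matches some $g_\tau$ is within $C|\varepsilon|$ of $P_*$. So $g$ is admissible for small $\varepsilon$, and $M$ and $\ell$ in \eqref{choice} can be chosen independently of $\varepsilon$. Since $h$ is constant, $F=0$. By Propositions \ref{lim} and \ref{imp}, every subsequential limit $(P,q)$ solves
\begin{equation}\label{P0}
\partial_sq=\rho^2V\partial_\eta^2q\,,\qquad V=\sqrt{U_P^2+q}\,,\qquad q|_{\eta=0}=g^2-U_P^2\,,\qquad q\in\mathcal W\,,
\end{equation}
and satisfies
\begin{equation}\label{small}
\|P-P_*\|+\|(1+\eta)^2q\|_{L^\infty}+\|(1+\eta)^2\partial_\eta^2q\|_{L^2}\le C|\varepsilon|\,.
\end{equation}
We show that, for any fixed $C$ and for small $\varepsilon$, the problem \eqref{P0}--\eqref{small} has at most one solution. This implies the convergence of the whole family.

Let $(P_1,q_1)$ and $(P_2,q_2)$ be two solutions, with corresponding $U_1,U_2$ and $V_1,V_2$. Put $q=q_1-q_2$ and
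\[
\mathcal N=\|P_1-P_2\|+\|q\|_{L^\infty}+\|\partial_\eta^2q\|_{L^2}\,.
\]
Then
\[
\partial_sq=\rho^2U_1\partial_\eta^2q+S\,,\qquad S=\rho^2(V_1-U_1)\partial_\eta^2q+\rho^2(V_1-V_2)\partial_\eta^2q_2\,,
\]
and \eqref{small} gives $\mathcal S:=\|(1+\eta)^2S\|_{L^2}\le C|\varepsilon|\mathcal N$.

On each wall let $\langle q\rangle(\eta)$ be the mean of $q$ with respect to $\rho^2U_1\dd s$. Integrating the equation in $s$ gives $|\langle q\rangle''|\le C\|S(\cdot,\eta)\|_{L^2}$. Two integrations from $\eta=\infty$ then yield
\begin{equation}\label{mean}
\|\langle q\rangle\|_{L^\infty}\le C\mathcal S\,.
\end{equation}
At $\eta=0$ we have $q=U_2^2-U_1^2$, so $\min_{\Sigma_k}|U_1-U_2|\le C\mathcal S$ for every $k$. By Lemma \ref{hopf}, $\|P_1-P_2\|\le C\mathcal S$, and hence $\|q|_{\eta=0}\|_{C^1}\le C\mathcal S$. Lemma \ref{par}(i) now gives
\[
\|\partial_sq\|_{L^2}^2+\|\partial_\eta^2q\|_{L^2}^2\le C\mathcal S(\mathcal S+\mathcal N)\,.
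\]
By Poincar\'e's inequality in $s$ and the embedding $\mathcal W\subset L^\infty$, the left-hand side controls $\|q-\langle q\rangle\|_{L^\infty}^2$. Altogether $\mathcal N^2\le C\mathcal S(\mathcal S+\mathcal N)\le C|\varepsilon|\mathcal N^2$. Thus $\mathcal N=0$ for small $\varepsilon$.

For a single solution we write \eqref{P0} as $\partial_sq=\rho^2U_P\partial_\eta^2q+S$, with $S=\rho^2(V-U_P)\partial_\eta^2q$. Then $\mathcal S=O(\varepsilon^2)$, and \eqref{mean} at $\eta=0$ is \eqref{FL}.

Finally, let $\rho=1$, $N=0$, and $\rot P_*=1$. For small $\varepsilon$, \cite[Theorem 3]{DIN} provides $\omega_0=1+O(\varepsilon)$ and a solution $q$ of \eqref{P0} with $P=\omega_0P_*$, such that $q$, $\partial_sq$, $\partial_\eta q$, and $\partial_\eta^2q$, multiplied by $(1+\eta)^{50}$, are $O(\varepsilon)$ in $L^2(Q)$. This solution satisfies \eqref{small}, so it coincides with ours. \qed

\appendix

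\section{The linear boundary layer equation: proof of Lemma \ref{par}}\label{appA}

(i) After mollifying in $s$, integrating by parts, and passing to the limit, we have
\[
\int_Q\partial_sq\,\partial_\eta^2q\dd s\dd\eta=-\int_{\partial D}q_0'(s)\,\partial_\eta q(s,0)\dd s\,.
\]
Moreover $\|\partial_\eta q(\cdot,0)\|_{L^2}\le C(\|q\|_{L^\infty}+\|\partial_\eta^2q\|_{L^2})$. Multiplying the equation by $\partial_\eta^2q$ and using Young's inequality gives the bound for $\partial_\eta^2q$. The bound for $\partial_sq$ then follows from the equation.

(ii) Since $\mathsf a$ is H\"older continuous, interior parabolic regularity \cite{LSU} shows that $q$ is a classical solution for $\eta>0$. For $\epsilon>0$, the function $q+\epsilon\eta$ solves the same equation and tends to $+\infty$ with $\eta$. It therefore attains its minimum over $\Sigma_k\times[0,\infty)$. If this happened at a point $(s_0,\eta_0)$ with $\eta_0>0$, the strong maximum principle would make the function constant on $\{s=s_0\}$, which is impossible. Thus $q+\epsilon\eta\ge\min_{\Sigma_k}q_0$. We let $\epsilon\to0$, and apply the same argument to $-q$. Letting $\eta\to\infty$ finally gives $\min_{\Sigma_k}q_0\le0\le\max_{\Sigma_k}q_0$. \qed

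\section{Admissible wall speeds: proof of Proposition \ref{examples}}

(i) Let $\epsilon=\|g-U_*\|_{L^\infty}$. If $P$ matches $g_\tau$, then $\min_{\Sigma_k}|U_P-U_*|\le\epsilon$ for every $k$. Lemma \ref{hopf} gives $\|P-P_*\|\le C\epsilon$. Hence \eqref{C} holds for $g_\tau$ when $\epsilon$ is small.

\smallskip
\noindent(iii) By reflection we may assume that the outer circle turns counterclockwise. For $\alpha\in\R^{N+1}$ consider the function
\[
\frac{\alpha_0}2|x|^2+\sum_{k=1}^N\Big(\pm\alpha_kR\log|x-X_k|-\alpha_0R^2\,\frac{X_k\cdot(x-X_k)}{|x-X_k|^2}\Big)\,,
\]
where the sign is $+$ if the $k$-th circle turns counterclockwise. We correct it in two steps so that it becomes constant on each wall.

On the unit circle the sum is $O(R|\alpha|)$ with all its derivatives, and we subtract its harmonic extension to the unit disk. On the $k$-th small circle, the quadratic term and the $k$-th summand add up to a constant. The other terms have derivatives of size $O(R|\alpha|)$ near $X_k$. So on this circle the corrected function differs from a constant by $O(R^2|\alpha|)$, in the $C^2$ norm with respect to the angle. We subtract the harmonic function in $D$ which has these differences as boundary values and vanishes on the unit circle. It is $O(R^2|\alpha|)$ by the maximum principle. By rescaled Schauder estimates, its gradient on $\partial D$ is $O(R|\alpha|)$.

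We have obtained the stream function of a flow $P_\alpha\in\E$, linear in $\alpha$, with
\begin{equation}\label{rods}
U_{P_\alpha}=\alpha_0+O(R|\alpha|)\ \text{ on }\Sigma_0\,,\qquad U_{P_\alpha}=\alpha_k+2\alpha_0X_k^\perp\cdot\bt+O(R|\alpha|)\ \text{ on }\Sigma_k\,.
\end{equation}
For small $R$ the map $\alpha\mapsto P_\alpha$ is injective, hence onto $\E$. We take $P_*=P_\alpha$ with $\alpha=(g_0,\dots,g_N)$. By \eqref{rods}, the parameters of all flows that match some $g_\tau$ are bounded uniformly in $R$. By compactness, it is enough to check the strict inequalities \eqref{C} when the error terms in \eqref{rods} are omitted.

In this case matching on $\Sigma_0$ means $\alpha_0=g_0$, and \eqref{C} holds there. On $\Sigma_k$ put $v=2g_0X_k^\perp\cdot\bt$. This function ranges over $[-b,b]$, where $b=2g_0|X_k|\le g_k/5$. We have
\[
U_P=\alpha_k+v\,,\qquad g_\tau=g_k+(1-\tau)v\,,
\]
and matching means $|\alpha_k-g_k|\le\tau b$. In particular $U_P\ge g_k-2b>0$. The function $U_P^2-g_\tau^2=(\alpha_k-g_k+\tau v)(U_P+g_\tau)$ is largest at $v=b$, where it is at most $(\alpha_k+b)^2-g_k^2$. Therefore
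\[
\min_{\Sigma_k}U_P^2+\min_{\Sigma_k}(g_\tau^2-U_P^2)\ge g_k^2-4\alpha_kb\ge g_k^2\Big(1-4\cdot\frac65\cdot\frac15\Big)=\frac{g_k^2}{25}>0\,.
\]

\noindent(ii) In a concentric annulus, the Batchelor flows are the combinations of $x^\perp$ and $x^\perp/|x|^2$. They are parametrized by their two constant wall speeds $\alpha_0,\alpha_1$. Solutions of the Dirichlet problem depend continuously in $C^1$ on smooth deformations of the domain. Hence, as the distance between the centers tends to zero, $\E$ is parametrized by $\alpha\in\R^2$ with $U_{P_\alpha}=\alpha_k+o(1)|\alpha|$ on $\Sigma_k$. The argument for (iii) applies with $v=0$. \qed

\end{document}
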